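\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath,enumerate}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\H{\mathbb H}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\X{\mathrm X}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cG{\mathcal G}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\pf{\noindent\textbf{Proof.} }
\def\fin{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\title{Precise estimates and uniform asymptotics for the heat kernel on all step-two Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

{\bf Abstract.} We study the heat kernel $p$ at time $1$ on an arbitrary step-two Carnot group. First, we show that $p(g)$ is comparable to an explicit integral over the geodesics which end near $g$. The constants depend only on the dimension of the first layer, and there is no assumption on the cut locus or on abnormal minimizers. We deduce polynomial upper and lower bounds for $p\,e^{d^2/4}$ with optimal exponents, and sharp bounds for all derivatives. Second, we give an asymptotic formula which is uniform on the whole group. On M\'etivier groups, in particular on nonisotropic Heisenberg groups, its remainder is $O(d^{-2})$. Third, we prove that at every point $p_h(g)e^{d^2(g)/4h}$ is asymptotic to $Ch^{-\sigma}|\ln h|^k$ as $h\to0^+$, and that the logarithm does occur.

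\medskip

{\bf Mathematics Subject Classification (2020):} {\bf 58J37, 35K08, 35H10, 43A80, 53C17, 60J65}

\medskip

{\bf Key words and phrases:} Heat kernel; Step-two Carnot groups; Precise estimates; Asymptotic behaviour; Abnormal geodesics; L\'evy area

\section{Introduction}

Let $G$ be a Carnot group with identity $o$, homogeneous dimension $Q$, dilations $\delta_r$ and sub-Laplacian $\Delta$. Write $d(g)$ for the Carnot-Carath\'eodory distance from $o$ to $g$, $p_h$ for the convolution kernel of $e^{h\Delta}$, and $p=p_1$. Since
\begin{align}\label{scal}
p_h(g)=h^{-\frac Q2}\,p(\delta_{1/\sqrt h}\,g),\qquad d(\delta_rg)=r\,d(g),
\end{align}
all questions about the size of $p_h$ are questions about $p$. General methods (see \cite{V90,S04}) give, for $0<\varpi<4$,
\begin{align}\label{classical}
c(\varpi)\,e^{-\frac{d^2(g)}{4-\varpi}}\le p(g)\le C\,(1+d(g))^{Q-1}e^{-\frac{d^2(g)}4},
\end{align}
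and hence Varadhan's formula $4h\ln p_h(g)\to-d^2(g)$ as $h\to0^+$.

Matching upper and lower bounds, and asymptotics which are uniform as $d(g)\to+\infty$, have been obtained one family of groups at a time. For isotropic Heisenberg groups and H-type groups, see \cite{HM89,BGG00,Li07,E09,Li10}. Li and Zhang \cite{LZ19} treated the nonisotropic Heisenberg groups. Their Theorems 2--4 give three formulas for three regimes, with remainder $O(d^{-1/2})$ near the cut locus. According to \cite[\S1]{LMZ}, they later covered a large class of groups which are both M\'etivier groups and GM-groups in the sense of \cite{Li21}. Their method is applied to Grushin operators in \cite{CLTY}. Li, Mao and Zhang \cite{LMZ} settled the free step-two group with three generators, which belongs to neither class. They proposed it as a model for three problems on step-two groups: uniform asymptotics together with precise bounds, sharp estimates for the derivatives, and the small-time behaviour at every point. For the last problem, the general results of \cite{BA88,BBN12,NS} exclude abnormal minimizers.

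In this paper we treat these problems on every step-two Carnot group.

\subsection{Preliminaries on step-two groups}

Every such group can be written as $G=\R^q\times\R^m$ with
\[
(x,t)\cdot(x',t')=\Big(x+x',\,t+t'+\tfrac12[x,x']\Big),\qquad \lambda\cdot[x,x']=\langle U(\lambda)x,x'\rangle ,
\]
where $U$ is an injective linear map from $\R^m$ to the skew-symmetric $q\times q$ matrices. Here $Q=q+2m$ and $\Delta=\sum_{j=1}^q\X_j^2$, with $\X_j=\partial_{x_j}+\frac12[x,e_j]\cdot\nabla_t$. After a linear change of the variable $t$, we assume that $|\lambda|$ is the Hilbert-Schmidt norm of $U(\lambda)$. We set
\[
\varrho=\max_\lambda\operatorname{rank}U(\lambda)\le q .
\]
The group is a M\'etivier group if $U(\lambda)$ is invertible for all $\lambda\ne0$. The groups of \cite{LZ19} are the M\'etivier groups with $m=1$.

For a path $\omega:[0,1]\to\R^q$ with $\omega(0)=0$, put
\[
A(\omega)=\frac12\int_0^1[\omega,d\omega],\qquad \bar\omega=\int_0^1\omega(s)\,ds,\qquad \omega^\circ=\omega-\bar\omega .
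\]
Then $d^2(g)$ is the minimum of $\|\dot\omega\|_2^2$ subject to $(\omega(1),A(\omega))=g$. We attach to $\omega$ a positive $m\times m$ matrix and a norm on $\R^m$:
\begin{align}\label{Gamma}
\langle\Gamma_\omega\lambda,\lambda\rangle=|\lambda|^2+\|U(\lambda)\omega^\circ\|_2^2,\qquad |\tau|_\omega=|\Gamma_\omega^{-1/2}\tau| .
\end{align}
The normal geodesic with initial covector $(\zeta,\theta)\in\R^q\times\R^m$ is the lift of
\begin{align}\label{geo}
\gamma(s)=\gamma_{\zeta,\theta}(s)=\int_0^se^{2uU(\theta)}\zeta\,du,\qquad\mbox{that is,}\quad \dot\gamma=\zeta+2U(\theta)\gamma .
\end{align}
Its endpoint is $\operatorname{Exp}(\zeta,\theta)=(\gamma(1),A(\gamma))$.

\subsection{Notations}

Unless stated otherwise, the constants $c,C$ and those implicit in $O$, $\lesssim$ and $\sim$ depend only on $q$. Further dependence is shown by a subscript. We write $f\sim w$ when $f\lesssim w\lesssim f$, also for positive matrices. The norms $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are taken on $[0,1]$, and $|E|$ is the Lebesgue measure of a set $E$.

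\subsection{Precise estimates for the heat kernel}

Given $g\in G$ and a covector $(\zeta,\theta)$, define $(y,\tau)\in G$ and $\cE\in\R$ by
\[
g=(y,\tau)\cdot\operatorname{Exp}(\zeta,\theta),\qquad \cE=\cE(g;\zeta,\theta)=|\zeta+y|^2+4\,\theta\cdot\tau .
\]
Thus $(y,\tau)$ is the amount by which the geodesic misses $g$, and $\cE$ is its energy $|\zeta|^2$ corrected for this error. Set
\[
\cN_r(g)=\big\{(\zeta,\theta);\ |\theta|\le r,\ |y|\le r,\ |\tau|_{\gamma_{\zeta,\theta}}\le r\big\}.
\]

\begin{theorem}\label{t1}
There is $r_0=r_0(q)$ such that, on every step-two Carnot group and for every $r\ge r_0$,
\begin{align}\label{main}
p(g)\sim_r\int_{\cN_r(g)}e^{-\frac14\cE(g;\zeta,\theta)}\,d\zeta\,d\theta,\qquad\forall g\in G .
\end{align}
Moreover, $\cE\ge d^2(g)-C_r$ on $\cN_r(g)$.
\end{theorem}

The integrand in \eqref{main} has no amplitude, and one does not need to know $d$ or the cut locus to write it down. The result is new in one respect even for nonisotropic Heisenberg groups: the constants do not depend on the eigenvalues of $U$, which may collide or tend to zero. An elementary volume estimate then improves both sides of \eqref{classical}.

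\begin{theorem}\label{t2}
On every step-two Carnot group,
\begin{align}\label{gauss}
(1+d(g))^{-m}\,e^{-\frac{d^2(g)}4}\lesssim p(g)\lesssim(1+d(g))^{\varrho-2}\,e^{-\frac{d^2(g)}4},\qquad\forall g\in G .
\end{align}
More precisely, $p(g)\gtrsim(\det\Gamma_\gamma)^{-1/2}e^{-d^2(g)/4}$ for every minimizer $\gamma$ from $o$ to $g$.
\end{theorem}

\begin{remark}
Both exponents are optimal. At a point outside the cut locus, $p_h(g)e^{d^2(g)/4h}$ is of order $h^{-(q+m)/2}$ by \cite{BA88}. Such points exist (see \cite{ABB}), so by \eqref{scal} the exponent $-m$ cannot be improved on any group. The exponent $\varrho-2$ is attained on the centre of the product of the isotropic Heisenberg group of dimension $\varrho+1$ with $\R^{q-\varrho}$; see \cite[Theorem 1]{LZ19}.
\end{remark}

\subsection{Uniform asymptotic behaviour of the heat kernel}

Let $N\ge1$, $g=(x,t)$ and $a=(a_1,\dots,a_N)\in(\R^q)^N$. For $|\theta|\le N$, put $S_k=(\pi k)^{-2}U(\theta)^{\mathrm T}U(\theta)$ and
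\begin{align}
\Lambda(\theta)=\Lambda_{x,a}(\theta)={}&\frac14\sum_{k\le N}\big\langle S_k(a_k-\sqrt2x),a_k-\sqrt2x\big\rangle\nonumber\\
&+\frac12\sum_{k>N}\Big(\big\langle S_k(I-S_k)^{-1}x,x\big\rangle-\ln\det(I-S_k)\Big).\label{Lambda}
\end{align}
The last series is the tail of the classical expansions of $1-u\cot u$ and $\ln(u/\sin u)$, and $\Lambda$ is strictly convex. Let $\cG_N(g)$ be the set of $a$ for which the equation $\nabla\Lambda(\theta)=t$ has a solution $\theta=\theta(a)$ with $|\theta|<N$. Define
\[
P_N(g)=\frac{(2\pi)^{-\frac m2}}{(4\pi)^{\frac{q(N+1)}2}}\int_{\cG_N(g)}\frac{\exp\big(-\frac14|x|^2-\frac14|a|^2+\Lambda(\theta)-\theta\cdot t\big)}{\sqrt{\det\nabla^2\Lambda(\theta)}}\,da .
\]

\begin{theorem}\label{t3}
There is $N_0=N_0(q)$ such that, on every step-two Carnot group,
\begin{align}\label{as1}
p(g)=P_N(g)\big(1+O(N^{-1})\big),\qquad\forall g\in G,\ N\ge N_0 .
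\end{align}
If $G$ is a M\'etivier group, then
\begin{align}\label{as2}
p(g)=P_N(g)\Big(1+O_G\big(N^{-1}(1+d(g))^{-2}\big)\Big),\qquad\forall g\in G,\ N\ge N_0 .
\end{align}
\end{theorem}

\begin{remark}
With $N=N_0$ fixed, \eqref{as2} is a single formula for the three regimes of \cite{LZ19}. Its remainder is $O(d^{-2})$, and it needs neither $m=1$ nor the GM-property. There are two limitations. The leading term is a positive integral of dimension $qN$, so on the groups of \cite{LZ19} it is less explicit than the terms found there. Outside the M\'etivier class, we obtain a remainder $o(1)$ at infinity only by letting $N$ grow with $d(g)$.
\end{remark}

\subsection{Estimates for the derivatives}

\begin{theorem}\label{t4}
On every step-two Carnot group, $|\X_j\ln p(g)|\lesssim d(g)$, and
\[
|\X_{j_1}\cdots\X_{j_l}\,\partial_t^\alpha p(g)|\lesssim_{l,\alpha}(1+d(g))^l\,p(g),\qquad\forall g\in G,\ l\in\N,\ \alpha\in\N^m .
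\]
\end{theorem}

This extends \cite[Theorem 5]{LZ19}, and shows that derivatives in $t$ cost no power of $d$. The first-order bound $|\X_j\ln p|\le C(1+d)$ is known on all Carnot groups; see \cite{BY}.

\subsection{Small-time asymptotic behaviour}

\begin{theorem}\label{t5}
For every point $g$ of a step-two Carnot group, there are $C(g)>0$, $k(g)\in\N$ and a rational number $\sigma(g)\in[\frac{q+m}2,\frac{q+\varrho}2+m-1]$ such that
\[
p_h(g)=C(g)\,h^{-\sigma(g)}\,|\ln h|^{k(g)}\,e^{-\frac{d^2(g)}{4h}}\,(1+o(1)),\qquad\mbox{as }h\to0^+ .
\]
\end{theorem}

The exponents are those of the volume of an explicit set of covectors; see \eqref{Vh} below.

\begin{proposition}\label{plog}
There is a step-two Carnot group with $q=6$ and $m=3$, and a point $g$ in it, such that $\sigma(g)=6$ and $k(g)=1$.
\end{proposition}

The precise bounds of \cite{LZ19} behave like a power of $d$ along each orbit of the dilations. By Proposition \ref{plog}, no estimate of that form can hold on all step-two groups.

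\subsection{Structure of the paper}

Section \ref{s2} shows that $\ln p$ is Lipschitz in $t$, by extracting a Wishart matrix from the L\'evy area. Section \ref{s3} shows that the Brownian bridge to $g$ stays at bounded distance from some geodesic, uniformly in $g$. Theorem \ref{t1} is proved in Section \ref{s4}, Theorems \ref{t2} and \ref{t4} in Section \ref{s5}, and Theorem \ref{t3} in Section \ref{s6}. Section \ref{s7} deals with small time.

Several tools are borrowed. The Fourier expansion of the area is due to L\'evy \cite{Le51}. Translation of Brownian motion by a geodesic, and integration by parts with the Malliavin matrix, are used as in \cite{Bi84,BA88}. The idea of turning the first poles of the oscillatory integral for $p$ into Gaussian variables, so as to get a positive integral, is due to Li and Zhang \cite{LZ21}; see also \cite{LMZ,CLTY}. In Section \ref{s6} we combine it with the saddle point method of Daniels \cite{Da54}.

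\section{Regularity of $\ln p$ in the central variable}\label{s2}

Let $a_k,b_k$ ($k\ge1$) be independent $N(0,2I_q)$ vectors. Then
\[
\beta(s)=\sum_{k\ge1}\frac{\sqrt2}{2\pi k}\big(a_k\sin2\pi ks+b_k(1-\cos2\pi ks)\big)
\]
is the bridge from $0$ to $0$ of the Brownian motion generated by the Laplacian of $\R^q$. Given $x$, put $B(s)=\beta(s)+sx$. If $\omega'$ is a loop at $0$, integration by parts gives
\begin{align}\label{polar}
A(\omega+\omega')=A(\omega)+\int_0^1[\omega,d\omega']+A(\omega').
\end{align}
In particular we have L\'evy's expansion
\begin{align}\label{levy}
A(B)=A(\beta)+[\bar\beta,x]=\sum_{k\ge1}\frac{[a_k-\sqrt2x,b_k]}{2\pi k},\qquad\bar\beta=\sum_{k\ge1}\frac{\sqrt2\,b_k}{2\pi k}.
\end{align}
The diffusion generated by $\Delta$ consists of Brownian motion and its area. Hence
\begin{align}\label{pf}
p(x,t)=(4\pi)^{-\frac q2}e^{-\frac{|x|^2}4}f_x(t),\qquad\mbox{where $f_x$ is the density of $A(B)$.}
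\end{align}

\begin{lemma}\label{l1}
Let $M\ge1$. On an enlarged probability space, $A(\beta)=A'+Z$, where $Z$ is independent of $(\bar\beta,A')$ and has a density $\varphi\in C^M(\R^m)$ with $0<\varphi\lesssim_M1$ and $|\partial^\alpha\varphi|\lesssim_M\varphi$ for $|\alpha|\le M$.
\end{lemma}

\pf Put $K=q+M+1$ and $n=K+2q+1$. Consider the $2q\times n$ matrix whose columns are $\sqrt{n/k}\,(a_k,b_k)$, $k\le n$. We may write it as $\xi+\eta$, where $\xi$ has independent $N(0,2)$ entries and $\eta$ is a Gaussian matrix independent of $\xi$. Let $\mathfrak a(a,b)=[a,b]$. For any orthonormal basis $(e_j)$ of $\R^n$,
\[
\sum_{k\le n}\frac{[a_k,b_k]}{2\pi k}=\frac1{2\pi n}\sum_{j\le n}\mathfrak a\big((\xi+\eta)e_j\big).
\]
Also, $\sum_{k\le n}b_k/k$ is a function of $(\xi+\eta)v$, where $v=(k^{-1/2})_{k\le n}$. Choose the basis, measurably in $\eta$, so that $e_1,\dots,e_K$ are orthogonal to $v$ and to the rows of $\eta$. The vectors $\xi e_j$ are independent $N(0,2I_{2q})$ vectors, independent of $\eta$. So $Z=(2\pi n)^{-1}\sum_{j\le K}\mathfrak a(\xi e_j)$ is independent of $(\bar\beta,A(\beta)-Z)$.

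View $\xi e_j$ as $z_j\in\C^q$ and put $S=\sum_{j\le K}z_jz_j^*$. Then $Z=\Pi S$, where $\lambda\cdot\Pi S=(4\pi n)^{-1}\tr(U(\lambda)^{\mathrm T}\,\Im S)$. By our normalization, $\Pi$ is a fixed multiple of an orthogonal projection of the Hermitian matrices onto $\R^m$, and $\Pi I=0$. The matrix $S$ has the complex Wishart density (see \cite{Go63})
\[
W(S)=c_M\,(\det S)^{M+1}e^{-\frac14\tr S}\,\mathbf 1_{\{S>0\}},
\]
which is of class $C^M$. For $S>0$ and any derivative $D$ of order at most $M$,
\[
|DW(S)|\lesssim_M(1+\|S^{-1}\|)^M\,W(S)\lesssim_MW(S+I),
\]
because $\det(S+I)\ge(1+\|S^{-1}\|)\det S$. We integrate over the fibres of $\Pi$, which are invariant under $S\mapsto S+I$, and get $|\partial^\alpha\varphi|\lesssim_M\varphi$. Finally, a probability density with $|\nabla\varphi|\lesssim_M\varphi$ is positive and $O_M(1)$. \fin

Consequently,
\begin{align}\label{mix}
f_x(t)=\EE\,\varphi\big(t-A'-[\bar\beta,x]\big).
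\end{align}

\begin{corollary}\label{c1}
There is $L=L(q)\ge1$ with the following properties.
\begin{enumerate}[(i)]
\item $f_x(t+v)\le e^{L|v|}f_x(t)$. Hence $\PP(|A(B)-t|\le K)\sim_Kf_x(t)$ for $K>0$.
\item $|d^2(x,t)-d^2(x,t')|\le4L|t-t'|$.
\item Every minimizer is of the form $\gamma_{\zeta,\theta}$ with $|\theta|\le L$.
\end{enumerate}
\end{corollary}

\pf Part (i) follows from \eqref{mix} with $M=1$. Part (ii) follows from (i), \eqref{scal} and Varadhan's formula. Let $\gamma$ be a minimizer and $\omega$ a loop of finite energy. By (ii) and \eqref{polar}, applied to $\gamma+\varepsilon\omega$ with $\varepsilon\to0$, we have $|\int\langle\dot\gamma,\dot\omega\rangle|\le2L|\int[\gamma,\dot\omega]|$. So there is $\theta$ with $|\theta|\le L$ such that $\int\langle\dot\gamma,\dot\omega\rangle=2\theta\cdot\int[\gamma,\dot\omega]$ for all $\omega$. This means that $\dot\gamma-2U(\theta)\gamma$ is constant. \fin

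That minimizers are normal in step two is classical (see \cite{ABB}). What we need is the uniform bound on $\theta$.

\section{Concentration of the bridge near geodesics}\label{s3}

Define a random vector $\hat\theta$ and a random loop $R$ by
\begin{align}\label{hat}
A(B)=\tfrac12[\bar B,x]+\Gamma_B\hat\theta,\qquad R(s)=\beta(s)-2U(\hat\theta)\int_0^sB^\circ .
\end{align}
One can think of $\hat\theta$ as a regularized least squares estimate of $\theta$ in \eqref{geo}, and of $R$ as the residual.

\begin{proposition}\label{pconc}
There is $K_0=K_0(q)$ such that, for all $(x,t)\in G$, the event
\[
\Omega=\big\{|\hat\theta|\le K_0,\ \|R\|_2\le K_0,\ |A(B)-t|\le K_0\big\}
\]
satisfies $\PP(\Omega)\gtrsim f_x(t)$.
\end{proposition}

\pf Let $\psi(v)=(L+1)\sqrt{1+|v|^2}$, and let $\mu$ be the probability measure proportional to $e^{-\psi(A(B)-t)}\PP$. By Corollary \ref{c1}(i), the normalizing constant is $\sim f_x(t)$ and $\EE_\mu|A(B)-t|\lesssim1$. We claim that
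\begin{align}\label{moments}
\EE_\mu|\hat\theta|^2\lesssim1,\qquad\EE_\mu|R(s)|^2\lesssim1,\quad\forall s\in[0,1].
\end{align}
Granted this, $\mu(\Omega)\ge\frac12$ for $K_0$ large, and the result follows since $e^{-\psi}\le1$.

We first truncate. Let $\cH_n\subset L^2([0,1];\R^q)$ be the space of trigonometric polynomials of degree at most $n$ with mean zero, and let $\pi_n$ be the orthogonal projection onto it. The element $w\in\cH_n$ with orthonormal coordinates $(a_k,b_k)_{k\le n}$ has density proportional to $e^{-|w|^2/4}$. Put $B_n(s)=sx+\int_0^sw$ and $A_n(w)=A(B_n)$. Let $J=J(w):\cH_n\to\R^m$ be the differential of $A_n$. By \eqref{polar},
\[
J^*\lambda=\pi_nU(\lambda)B_n^\circ,\qquad Jw=2A_n-[\bar B_n,x].
\]
By \eqref{levy}, the Hessian $H_\lambda$ of $\lambda\cdot A_n$ is constant, has trace zero, and satisfies $\|H_\lambda\|_{HS}\le|\lambda|$. Put
\[
\Gamma=I+JJ^*,\qquad\theta_n=\tfrac12\Gamma^{-1}Jw,\qquad F(w)=\tfrac14|w|^2+\psi(A_n(w)-t).
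\]
The operators $\Gamma^{-1}$, $\Gamma^{-1}J$ and $J^*\Gamma^{-1}J$ have norm at most $1$.

Fix $e\in\cH_n$ and $\lambda\in\R^m$ of norm at most $1$. Consider the vector field
\[
V=e+J^*\nu,\qquad\mbox{with }\nu=\Gamma^{-1}(\lambda-Je).
\]
Then $\nu=\lambda-JV$, the quantities $|\nu|$, $|V|$ and $|JV|$ are $O(1)$, and
\begin{align}\label{wV}
\langle w,V\rangle=\langle w-2J^*\theta_n,e\rangle+2\lambda\cdot\theta_n .
\end{align}
Differentiating the identities $V=e+J^*\nu$ and $\nu=\lambda-JV$, we find
\[
DV=H_\nu-J^*\Gamma^{-1}(JH_\nu+T),\qquad\mbox{where }\lambda'\cdot Tu=\langle H_{\lambda'}V,u\rangle\ \ (\lambda'\in\R^m,\ u\in\cH_n).
\]
The second term has rank at most $m$ and norm $O(1)$. Hence $|\dv V|+\|DV\|_{HS}\lesssim1$. Since $\nabla\psi$ and $\nabla^2\psi$ are bounded,
\begin{align*}
\nabla F\cdot V-\dv V&=\tfrac12\langle w,V\rangle+\nabla\psi\cdot JV-\dv V=\tfrac12\langle w,V\rangle+O(1),\\
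\nabla^2F(V,V)&=\tfrac12|V|^2+\langle H_{\nabla\psi}V,V\rangle+\nabla^2\psi(JV,JV)=O(1).
\end{align*}
Two integrations by parts give the standard identity
\[
\int(\nabla F\cdot V-\dv V)^2e^{-F}dw=\int\big(\nabla^2F(V,V)+\tr(DV\,DV)\big)e^{-F}dw .
\]
Therefore \eqref{wV} has second moment $O(1)$ under the probability measure proportional to $e^{-F}dw$, uniformly in $n$.

Take first $e=0$. Take next $\lambda=0$ and $e=\pi_n(\mathbf 1_{[0,s]}v)$, with $v\in\R^q$ a unit vector. As $n\to\infty$, almost surely along a subsequence, $A_n\to A(B)$, $B_n\to B$ uniformly, $\Gamma\to\Gamma_B$ and $\theta_n\to\hat\theta$. So \eqref{wV} tends to $2\lambda\cdot\hat\theta$ in the first case and to $\langle R(s),v\rangle$ in the second. The normalizing constants converge by bounded convergence, and Fatou's lemma gives \eqref{moments}. \fin

\section{Proof of Theorem \ref{t1}}\label{s4}

It is clear from \eqref{Gamma} that
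\begin{align}\label{stab}
\|\omega-\omega'\|_2\le K\quad\Longrightarrow\quad\Gamma_\omega\sim_K\Gamma_{\omega'} .
\end{align}

\begin{lemma}\label{l2}
Let $\gamma=\gamma_{\zeta,\theta}$ and $\gamma'=\gamma_{\zeta',\theta'}$, with $|\theta|,|\theta'|\le r$. Then
\begin{align}
&\|U(\lambda)\dot\gamma\|_\infty\lesssim_r\|U(\lambda)\gamma^\circ\|_2,\qquad\forall\lambda\in\R^m,\label{rev}\\
&\|\gamma'-\gamma\|_\infty\sim_r\|\gamma'-\gamma\|_2\sim_r|\zeta'-\zeta+2U(\theta'-\theta)\bar\gamma|+\|U(\theta'-\theta)\gamma^\circ\|_2 .\label{dist}
\end{align}
\end{lemma}

\pf Let $P$ be the characteristic polynomial of $2U(\theta)$, so that $P(\frac d{ds})\dot\gamma=0$. The solutions of $P(\frac d{ds})\ddot u=0$ satisfy $\|\dot u\|_\infty\lesssim_r\|u\|_2$, by compactness in the coefficients of $P$ and the normalized initial data. Applied to the components of $U(\lambda)\gamma^\circ$, this is \eqref{rev}.

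Next, $D=\gamma'-\gamma$ solves
\[
D(s)-2U(\theta')\int_0^sD=\int_0^s\phi,\qquad\mbox{with }\phi=\zeta'-\zeta+2U(\theta'-\theta)\gamma .
\]
By Gronwall's lemma and the same remark, $\|D\|_\infty\lesssim_r\|\phi\|_2\lesssim_r\|\int_0^\cdot\phi\|_2\lesssim_r\|D\|_2$. Since $\|\phi\|_2\sim|\bar\phi|+\|\phi^\circ\|_2$, we get \eqref{dist}. \fin

\subsection{The mass of a tube}

\begin{lemma}\label{l3}
Let $r\ge1$, $g=(x,t)$, $(\zeta,\theta)\in\cN_r(g)$ and $\gamma=\gamma_{\zeta,\theta}$. Then $\cE\ge d^2(g)-C_r$. Moreover, there is $K(r)$ such that, for $K\ge K(r)$,
\begin{align}\label{tube}
e^{-\frac{|x|^2}4}\,\PP\big(\|B-\gamma\|_2\le K,\ |A(B)-t|\le K\big)\sim_{r,K}\frac{e^{-\cE/4}}{\sqrt{\det\Gamma_\gamma}} .
\end{align}
\end{lemma}

\pf Constants may depend on $r$ in this proof. The path $\tilde\gamma(s)=\gamma(s)+sy$ ends at $x$. Put $\tau'=t-A(\tilde\gamma)$. We have
\[
A(\tilde\gamma)=A(\gamma)+[\bar\gamma,y]+\tfrac12[y,\gamma(1)],\qquad2U(\theta)\bar\gamma=\gamma(1)-\zeta,\qquad\|\dot\gamma\|_2=|\zeta| .
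\]
It follows that
\[
\tau'=\tau-[\bar\gamma,y],\qquad\cE=\|\dot{\tilde\gamma}\|_2^2+4\theta\cdot\tau' ,
\]
and $|\tau'|_\gamma\lesssim1$ by \eqref{rev}. For a loop $\omega$, write $J\omega=\int[\gamma,d\omega]$. By \eqref{geo} and \eqref{polar},
\begin{align}\label{Xi}
\int\langle\dot{\tilde\gamma},d\omega\rangle=2\theta\cdot J\omega,\qquad A(\tilde\gamma+\omega)-t=\Xi(\omega):=J\omega-\tau'+A(\omega)+[\bar\omega,y].
\end{align}

Define $J_n:\cH_n\to\R^m$ by $J_nw=\int[\gamma,w]$, so that $J_n^*\lambda=\pi_nU(\lambda)\gamma^\circ$. The $k$-th Fourier coefficient of a $C^1$ function $\phi$ on $[0,1]$ is $O(\|\dot\phi\|_\infty/|k|)$. By \eqref{rev}, we can thus fix $n=n(r)\ge r+q$ such that $I+J_nJ_n^*\sim\Gamma_\gamma$. Let $w$ be as in Section \ref{s3}. In coordinates adapted to the singular values $s_j$ of $J_n$, we see that
\begin{align}
\PP(|J_nw-z|\le C)&\lesssim_C(\det\Gamma_\gamma)^{-1/2},&&\forall z\in\R^m,\label{sb1}\\
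\PP(|w|\le C',\ |J_nw-z|\le C')&\gtrsim_C(\det\Gamma_\gamma)^{-1/2},&&\mbox{if }|z|_\gamma\le C,\label{sb2}
\end{align}
where $C'$ depends on $C$ and $r$. For \eqref{sb2}, require $|w_j-z_j/s_j|\le1/s_j$ when $s_j>1$, and $|w_j|\le1$ for all other coordinates.

In particular, there is a loop $\omega$ with $\|\dot\omega\|_2\lesssim1$ and $|J\omega-\tau'|\lesssim1$. By \eqref{Xi}, the path $\tilde\gamma+\omega$ has area $t+O(1)$ and energy
\[
\cE+4\theta\cdot(J\omega-\tau')+\|\dot\omega\|_2^2=\cE+O(1).
\]
Corollary \ref{c1}(ii) now gives the first assertion.

By the Cameron-Martin formula and \eqref{Xi}, the left side of \eqref{tube} equals
\[
e^{-\cE/4}\,\EE\big[e^{-\theta\cdot(J\beta-\tau')};\,E\big],\qquad E=\big\{\|\beta+sy\|_2\le K,\ |\Xi(\beta)|\le K\big\}.
\]
On $E$ we have $-\theta\cdot(J\beta-\tau')=\theta\cdot A(\beta)+O_K(1)$. Split $\beta=\beta'+\beta''$ into the modes $k\le n$ and $k>n$. These parts are independent, $\dot\beta'=w$, and $A(\beta)=A(\beta')+A(\beta'')$.

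{\it Upper bound.} On $E$, the Fourier coefficients of $\beta$ are $O_K(1)$, hence so are $|w|$ and $A(\beta')$. Thus $J_nw$ lies within $O_K(1)$ of a point which depends only on $\beta''$. We condition on $\beta''$ and use \eqref{sb1}. It remains to note that, as $n\ge r$,
\[
\EE\,e^{\theta\cdot A(\beta'')}=\prod_{k>n}\det\big(I-(\pi k)^{-2}U(\theta)^{\mathrm T}U(\theta)\big)^{-1/2}\lesssim1 .
\]

{\it Lower bound.} The centred Gaussian vector $J\beta''$ has covariance at most $2\Gamma_\gamma$. So, with probability at least $\frac12$,
\[
\|\beta''\|_2+|A(\beta'')|+|J\beta''|_\gamma\lesssim1 .
\]
Given such a $\beta''$, apply \eqref{sb2} with $z=\tau'-J\beta''$. On the resulting event, $A(\beta)=O(1)$, and $E$ holds if $K\ge K(r)$. \fin

\subsection{Summation over the geodesics}

Let $\mathcal T(B)$ be the set of $(\zeta,\theta)\in\cN_r(g)$ with $\|B-\gamma_{\zeta,\theta}\|_2\le K$. By Lemma \ref{l3}, \eqref{stab} and Fubini's theorem,
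\begin{align}\label{fub}
\int_{\cN_r(g)}e^{-\cE/4}\,d\zeta\,d\theta\sim_{r,K}e^{-\frac{|x|^2}4}\,\EE\Big[\sqrt{\det\Gamma_B}\ |\mathcal T(B)|\,;\ |A(B)-t|\le K\Big].
\end{align}
Suppose that $\mathcal T(B)$ contains a point $(\zeta,\theta)$. By \eqref{dist} and \eqref{stab}, any other point $(\zeta',\theta')$ of it satisfies $|\Gamma_B^{1/2}(\theta'-\theta)|\lesssim_{r,K}1$. For given $\theta'$, the vector $\zeta'$ lies in a ball of radius $O_{r,K}(1)$. Hence $|\mathcal T(B)|\lesssim_{r,K}(\det\Gamma_B)^{-1/2}$. By Corollary \ref{c1}(i) and \eqref{pf}, the right side of \eqref{fub} is $\lesssim_{r,K}p(g)$.

For the converse, by Proposition \ref{pconc}, it suffices to show that $|\mathcal T(B)|\gtrsim(\det\Gamma_B)^{-1/2}$ on $\Omega$, once $r$ and $K$ exceed a constant depending only on $q$. Assume that $\Omega$ holds. Put $\hat\zeta=x-2U(\hat\theta)\bar B$ and $\hat\gamma=\gamma_{\hat\zeta,\hat\theta}$. By \eqref{hat} and \eqref{geo},
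\[
(B-\hat\gamma)(s)=2U(\hat\theta)\int_0^s(B-\hat\gamma)+R(s),\qquad R(1)=0 .
\]
Gronwall's lemma gives $\|B-\hat\gamma\|_2+|x-\hat\gamma(1)|\lesssim1$. The set
\[
\mathcal S=\Big\{(\zeta,\theta);\ |\Gamma_B^{1/2}(\theta-\hat\theta)|\le1,\ \Big|\zeta-\hat\zeta+2U(\theta-\hat\theta)\int_0^1\hat\gamma\Big|\le1\Big\}
\]
has measure $\sim(\det\Gamma_B)^{-1/2}$. Let $(\zeta,\theta)\in\mathcal S$, $\gamma=\gamma_{\zeta,\theta}$ and $D=B-\gamma$. By \eqref{dist} and \eqref{stab},
\[
|\theta|+\|D\|_2+|y|\lesssim1,\qquad\Gamma_\gamma\sim\Gamma_B .
\]
It remains to prove that $|\tau|_\gamma\lesssim1$.

From $\dot\gamma=\gamma(1)+2U(\theta)\gamma^\circ$ we get $A(\gamma)=\frac12[\bar\gamma,\gamma(1)]+(\Gamma_\gamma-I)\theta$. Comparing with \eqref{hat}, and using $t=A(B)+O(1)$, we obtain
\[
\tau=\tfrac12[\bar\gamma,y]+\tfrac12[\bar D-y,\gamma(1)]+\Gamma_B(\hat\theta-\theta)+(\Gamma_B-\Gamma_\gamma)\theta+O(1).
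\]
Let $\langle\Gamma_\gamma\lambda,\lambda\rangle\le1$. By \eqref{rev}, $\|U(\lambda)\dot\gamma\|_\infty+\|U(\lambda)\gamma\|_\infty\lesssim1$. So the first two terms have bounded scalar product with $\lambda$. So does the third, by the definition of $\mathcal S$. Finally,
\[
\lambda\cdot(\Gamma_B-\Gamma_\gamma)\theta=\int_0^1\langle U(\lambda)B^\circ,U(\theta)D^\circ\rangle+\int_0^1\langle U(\lambda)D^\circ,U(\theta)\gamma^\circ\rangle .
\]
The first integral is $O(1)$. The second equals $-\frac12\int\langle D^\circ,U(\lambda)(\dot\gamma-\gamma(1))\rangle$, which is $O(1)$ as well. Thus $\mathcal S\subset\mathcal T(B)$ when $r$ and $K$ are large enough. We fix $r_0>L$ accordingly, and Theorem \ref{t1} is proved. \fin

\section{Proofs of Theorems \ref{t2} and \ref{t4}}\label{s5}

Write $d=d(g)$ and $r=r_0$.

\subsection{The lower bound in \eqref{gauss}}

By Corollary \ref{c1}(iii), a minimizer $\gamma$ has a covector in $\cN_r(g)$ with $y=0$, $\tau=0$ and $\cE=d^2$. Lemma \ref{l3} and Corollary \ref{c1}(i) give $p(g)\gtrsim(\det\Gamma_\gamma)^{-1/2}e^{-d^2/4}$. Moreover, $\Gamma_\gamma\le(1+d^2)I$.

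\subsection{The upper bound in \eqref{gauss}}

By Theorem \ref{t1}, after summing over the levels of $\cE$, it is enough to prove that
\begin{align}\label{vol}
\big|\{(\zeta,\theta)\in\cN_r(g);\ \cE\le d^2+j\}\big|\lesssim j\,(d+j)^{\varrho-2},\qquad j=1,2,\dots
\end{align}
Write $\theta=u\vartheta$, with $0\le u\le r$ and $|\vartheta|=1$. We fix $\vartheta$ and bound the measure in the variables $(\zeta,u)$.

Decompose $\zeta=\zeta_0+\zeta'$ along the kernel and the range of $U(\vartheta)$, and likewise $x$ and $y$. The range has dimension $l\in[2,\varrho]$. We have $\zeta_0+y_0=x_0$, so $|\zeta_0-x_0|\le r$. Also,
\[
|\theta\cdot\tau|\le r\langle\Gamma_\gamma\theta,\theta\rangle^{1/2}\lesssim1+|\zeta'| .
\]
Hence $\cE=|x_0|^2+|\zeta'|^2+O(1+|\zeta'|)$. Put $d_0=(d^2-|x_0|^2)^{1/2}$. On the set in \eqref{vol} we have $|\cE-d^2|\lesssim j$, and therefore
\[
\big||\zeta'|-d_0\big|\le Cj .
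\]

Next choose a plane, identified with $\C$, on which $U(\vartheta)$ acts as multiplication by $\imath s_1$, where $s_1=\|U(\vartheta)\|\in[q^{-1/2},1]$. Let $\zeta_1$ be the component of $\zeta$ in this plane. The corresponding component of $\gamma(1)$ is $\chi(s_1u)\zeta_1$, with
\[
\chi(v)=\frac{e^{2\imath v}-1}{2\imath v}.
\]
The curve $\chi$ is an immersion of $\R$. Indeed $\chi'(0)=\imath$, and $\chi'(v)=0$ with $v\neq0$ would force $|1-2\imath v|=1$. So, for fixed $\zeta$, the set of $u\in[0,r]$ with $|y|\le r$ has measure $O(|\zeta_1|^{-1})$. The function $|\zeta_1|^{-1}$ is integrable on the unit sphere of $\R^l$. Thus the measure in $(\zeta,u)$ is at most
\[
C\int_{||\zeta'|-d_0|\le Cj}\frac{d\zeta'}{|\zeta_1|}\lesssim j\,(d_0+j)^{l-2}.
\]
Integration in $\vartheta$ gives \eqref{vol}, and Theorem \ref{t2} follows. \fin

\subsection{The derivatives}

Use \eqref{mix} with $M>|\alpha|+|\alpha'|$. The vector $\bar\beta$ has law $N(0,\frac16I)$, and $\varphi$ is bounded. Splitting according to whether $|\bar\beta|\le1+d$, we get
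\[
|\partial_x^{\alpha'}\partial_t^\alpha f_x(t)|\lesssim_M\EE\Big[|\bar\beta|^{|\alpha'|}\varphi\big(t-A'-[\bar\beta,x]\big)\Big]\lesssim_M(1+d)^{|\alpha'|}f_x(t)+e^{-(1+d)^2}.
\]
The last term is $O(f_x(t))$ by the lower bound in \eqref{gauss}. Since $|x|\le d$, the second estimate of Theorem \ref{t4} follows from \eqref{pf} and the form of $\X_j$.

This also gives the first estimate when $d\ge1$. Replacing $\beta$ by $-\beta$ in \eqref{levy} shows that $p$ is even in $x$. So for $d\le1$ we have $|\X_jp|\lesssim|x|\le d$, while $p\sim1$. \fin

\section{Proof of Theorem \ref{t3}}\label{s6}

We condition on $a=(a_1,\dots,a_N)$ in \eqref{levy}. Integrating first in the $b_k$ and then in the $a_k$ with $k>N$, we find
\[
\EE\big[e^{\theta\cdot A(B)}\,\big|\,a\big]=e^{\Lambda(\theta)},\qquad|\theta|\le N .
\]
Let $f_x(\cdot|a)$ be the conditional density of $A(B)$. The tilted density
\[
\tilde f_\theta(t')=e^{\theta\cdot t'-\Lambda(\theta)}f_x(t'|a)
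\]
has mean $\nabla\Lambda(\theta)$ and covariance $\Sigma=\nabla^2\Lambda(\theta)$. Let $\kappa$ be the least eigenvalue of $\Sigma$, and put $\delta=(N\sqrt\kappa)^{-1}$.

\subsection{A local limit theorem}

\begin{lemma}\label{l4}
Let $N\ge N_0(q)$ and $|\theta|\le N$. Then $\kappa\gtrsim N^{-1}$, so $\delta\lesssim N^{-1/2}$. Uniformly in $x$, $a$ and $v\in\R^m$,
\[
\tilde f_\theta(\nabla\Lambda(\theta)+v)=(2\pi)^{-\frac m2}(\det\Sigma)^{-\frac12}\Big(e^{-\frac12\langle\Sigma^{-1}v,v\rangle}+O(\delta)\Big).
\]
For $v=0$, the error $O(\delta)$ can be replaced by $O(\delta^2)$.
\end{lemma}

\pf Under the tilted law, the blocks $b_k$ ($k\le N$) and $(a_k,b_k)$ ($k>N$) are independent and Gaussian. Their covariances lie between $I$ and $3I$, because the Hessian of $\theta\cdot A(B)$ in these variables has norm at most $1/2\pi$. Hence $\lambda\cdot(A(B)-\nabla\Lambda(\theta))$ has the law of $\sum_j\big(\mu_j(\xi_j^2-1)+\ell_j\xi_j\big)$, with independent standard normal $\xi_j$ and
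\[
\max_j|\mu_j|\lesssim\frac{|\lambda|}N,\qquad\sum_j\mu_j^2\sim\frac{|\lambda|^2}N,\qquad\sigma^2:=\langle\Sigma\lambda,\lambda\rangle=\sum_j(2\mu_j^2+\ell_j^2).
\]
This gives $\kappa\gtrsim N^{-1}$ and $|\mu_j|\lesssim|\lambda|/N\le\delta\sigma$. The characteristic function is
\[
\Phi(\lambda)=\prod_j(1-2\imath\mu_j)^{-\frac12}\exp\Big(-\imath\mu_j-\frac{\ell_j^2}{2(1-2\imath\mu_j)}\Big).
\]

For $\sigma\le\delta^{-1/3}$, Taylor's formula yields
\[
\Phi(\lambda)=e^{-\sigma^2/2}\Big(1-\imath\,C_3(\lambda)+O\big(\delta^2(\sigma^4+\sigma^6)\big)\Big).
\]
Here $6C_3$ is the third cumulant, which is odd in $\lambda$ and $O(\delta\sigma^3)$.

For $\sigma\ge\delta^{-1/3}$, put $u=1+|\lambda|^2/N^2\le1+\delta^2\sigma^2$. Then
\[
-\ln|\Phi(\lambda)|=\sum_j\Big(\frac14\ln(1+4\mu_j^2)+\frac{\ell_j^2}{2(1+4\mu_j^2)}\Big)\gtrsim\frac{\sigma^2}u+N\ln u .
\]
The first term on the right comes from $1+4\mu_j^2\lesssim u$. The second comes from the concavity of the logarithm, since $\mu_j^2\lesssim u-1$ and $\sum\mu_j^2\gtrsim N(u-1)$. Now $\sigma^2/u\ge\frac12\delta^{-2/3}$ and $e^{-c\sigma^2/u}\lesssim u^m(1+\sigma^2)^{-m}$. So, for $N$ large,
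\[
|\Phi(\lambda)|\lesssim e^{-c\delta^{-2/3}}(1+\sigma^2)^{-m}.
\]
The lemma follows by Fourier inversion in the variable $\Sigma^{1/2}\lambda$. At $v=0$ the odd term $C_3$ integrates to zero. \fin

\subsection{The proof of \eqref{as1}}

We have $f_x(t)=\EE f_x(t|a)$. Let $\theta$ maximize $\theta\cdot t-\Lambda(\theta)$ over the closed ball of radius $N$. Then
\begin{align}\label{KKT}
t=\nabla\Lambda(\theta)+s\,\theta/N,\qquad s\ge0 .
\end{align}
If $a\in\cG_N(g)$, then $s=0$. By Lemma \ref{l4}, these $a$ contribute to $p(g)$ the integral which defines $P_N(g)$, with an extra factor $1+O(\delta^2)$ in the integrand.

If $a\notin\cG_N(g)$, then $|\theta|=N$. Let $v$ range over the ball with centre $(s+\sqrt\kappa)\theta/N$ and radius $\sqrt\kappa/2$. Then $|t-v-\nabla\Lambda(\theta)|\le\frac32\sqrt\kappa$, and Lemma \ref{l4} gives $\tilde f_\theta(t)\lesssim\tilde f_\theta(t-v)$. In other words,
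\[
f_x(t|a)\lesssim e^{-\theta\cdot v}f_x(t-v|a).
\]
Moreover, $\theta\cdot v\ge N(s+\sqrt\kappa/2)\ge N|v|/3$. Averaging over the ball, we get
\begin{align}\label{bad}
f_x(t|a)\lesssim N^{\frac m2}\,e^{-\frac N4(s+\sqrt\kappa)}\int_{\R^m}e^{-\frac N6|v|}f_x(t-v|a)\,dv .
\end{align}
For $N\ge6(L+1)$, the expectation of the last integral is $O(f_x(t))$, by Corollary \ref{c1}(i). Since $N\sqrt\kappa\gtrsim\sqrt N$, the complement of $\cG_N(g)$ contributes $O(N^{m/2}e^{-c\sqrt N})\,p(g)$. This proves \eqref{as1}.

\subsection{The proof of \eqref{as2}}

On a M\'etivier group, $|U(\lambda)z|\gtrsim_G|\lambda||z|$. Put
\[
Y=\sum_{k\le N}k^{-2}|a_k-\sqrt2x|^2+N^{-1}(1+|x|^2).
\]
Under the tilted law, and given all the $a_k$, the variance of $\lambda\cdot A(B)$ is
\[
\sum_{k\ge1}\frac{|U(\lambda)(a_k-\sqrt2x)|^2}{2\pi^2k^2}.
\]
For $k>N$, the tilted mean of $a_k-\sqrt2x$ is $-\sqrt2(I-S_k)^{-1}x$, whose norm is at least $|x|$. Together with $\kappa\gtrsim N^{-1}$, this gives $\kappa\gtrsim_GY$.

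On the other hand, $|\nabla\Lambda(\theta)|\lesssim NY$ by \eqref{Lambda}. Hence \eqref{KKT} implies
\[
N\kappa+s\gtrsim_G1+|x|^2+|t|\sim_G(1+d(g))^2 .
\]
On $\cG_N(g)$ we thus have $\delta^2\lesssim_GN^{-1}(1+d(g))^{-2}$. In \eqref{bad} we have $N(s+\sqrt\kappa)\gtrsim_G\sqrt N(1+d(g))$, since $N\kappa\gtrsim1$. This proves \eqref{as2}. \fin

\section{Proofs of Theorem \ref{t5} and Proposition \ref{plog}}\label{s7}

We use the following theorem of Comte, Lion and Rolin \cite{CLR}. If the members of a globally subanalytic family of sets have finite volume, then this volume is a polynomial in globally subanalytic functions of the parameter and their logarithms. For one parameter $h\to0^+$, such functions have Puiseux expansions. So the volume either vanishes for small $h$, or equals
\begin{align}\label{CLR}
c\,h^\alpha|\ln h|^k(1+o(1)),\qquad\mbox{with }c>0,\ \alpha\in\mathbb Q,\ k\in\N .
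\end{align}
Fix $g$, and write $d=d(g)$ and $g_h=\delta_{1/\sqrt h}\,g$. Constants may now depend on $G$ and $g$.

\subsection{The order of magnitude}

Let $\cN^h$ be the set of $(\zeta,\theta)$ such that $(\zeta/\sqrt h,\theta)\in\cN_{r_0}(g_h)$. In terms of the error $(y,\tau)$ relative to $g$, it is given by
\[
|\theta|\le r_0,\qquad|y|^2\le r_0^2h,\qquad(\lambda\cdot\tau)^2\le r_0^2\big(h^2|\lambda|^2+h\|U(\lambda)\gamma^\circ\|_2^2\big)\quad\forall\lambda .
\]
These sets increase with $h$. They form a globally subanalytic family, since all the data are polynomial in $\zeta$ and analytic in the bounded variable $\theta$. Put
\[
V(h)=\big|\{(\zeta,\theta)\in\cN^h;\ \cE(g;\zeta,\theta)\le d^2+h\}\big| .
\]
This set contains a neighbourhood of the covector given by Corollary \ref{c1}(iii), and $|\zeta|\lesssim d+\sqrt h$ on it. So $0<V(h)\lesssim(1+h)^{q/2}$, and $V$ has the form \eqref{CLR} near $0$. It follows that $V(jh)\lesssim j^MV(h)$ for some $M$, all $j\ge1$ and all $h\le\frac12$.

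By Theorem \ref{t1}, $p(g_h)\sim h^{-q/2}\int_{\cN^h}e^{-\cE/4h}$, and $\cE\ge d^2-Ch$ on $\cN^h$. The last integral is at least $c\,e^{-d^2/4h}V(h)$, and at most $Ce^{-d^2/4h}\sum_{j\ge1}e^{-j/4}V(jh)$. Therefore
\begin{align}\label{Vh}
p_h(g)\sim h^{-q-m}\,V(h)\,e^{-\frac{d^2}{4h}},\qquad0<h\le\tfrac12 .
\end{align}
This determines $\sigma(g)$ and $k(g)$. The range of $\sigma(g)$ follows from \eqref{gauss}.

\subsection{Existence of the constant}

Put $\Theta(h)=h^{Q/2-\sigma(g)}|\ln h|^{k(g)}$, so that $e^{d^2/4h}p(g_h)\sim\Theta(h)$. By \eqref{as1}, it suffices to show that $e^{d^2/4h}P_N(g_h)/\Theta(h)$ converges for each fixed $N\ge N_0$. Indeed, the upper and lower limits of $e^{d^2/4h}p(g_h)/\Theta(h)$ then have ratio $1+O(N^{-1})$ for every $N$.

Let $(x,t)$ now denote the coordinates of $g_h$. Up to a constant factor,
\[
e^{\frac{d^2}{4h}}P_N(g_h)=\int_{\cG_N(g_h)}\frac{e^{-F}}{\sqrt{\det\nabla^2\Lambda(\theta)}}\,da=\int_\R e^{-s}\,v(h,s)\,ds,
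\]
where
\[
F=\frac{|x|^2+|a|^2}4+\theta\cdot t-\Lambda(\theta)-\frac{d^2}{4h},\qquad v(h,s)=\int_{\cG_N(g_h)\cap\{F\le s\}}\frac{da}{\sqrt{\det\nabla^2\Lambda(\theta)}} .
\]
We claim that, for $\eta\in\{\frac12,2\}$ and small $h$,
\begin{align}\label{dom}
\int_{\cG_N(g_h)}\frac{e^{-\eta F}}{\sqrt{\det\nabla^2\Lambda(\theta)}}\,da\lesssim_Ne^{\frac{\eta d^2}{4h}}\,p(g_{h/\eta})\lesssim\Theta(h).
\end{align}
This implies $e^{-s}v(h,s)\lesssim_Ne^{-|s|/2}\Theta(h)$. For fixed $s$, the function $v(\cdot,s)$ is the volume of a globally subanalytic family, namely a subgraph. So $v(h,s)/\Theta(h)$ converges by \eqref{CLR}, and dominated convergence finishes the proof.

To prove \eqref{dom}, put $x'=\sqrt\eta\,x$, $a'=\sqrt\eta\,a$ and $\Lambda'=\Lambda_{x',a'}$. By \eqref{Lambda}, $\Lambda'-\eta\Lambda$ is independent of $(x,a)$, and it is $O_N(1)$ in $C^2$ on the ball $|\theta|\le N$. At $\theta=\theta(a)$ we thus have
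\[
\nabla\Lambda'(\theta)=\eta t+O_N(1),\qquad\nabla^2\Lambda'(\theta)\sim_N\nabla^2\Lambda(\theta),
\]
the latter because both Hessians are $\gtrsim N^{-1}$. Apply Lemma \ref{l4} to $(x',a')$ at this $\theta$, on the ball of radius $cN^{-1/2}$ about $\nabla\Lambda'(\theta)$. We get
\[
\frac{e^{\eta(\Lambda(\theta)-\theta\cdot t)}}{\sqrt{\det\nabla^2\Lambda(\theta)}}\lesssim_N\int_{|z|\le C_N}f_{x'}(\eta t+z\,|\,a')\,dz .
\]
Multiply by $e^{-(|x'|^2+|a'|^2)/4}$ and integrate in $a$. By Corollary \ref{c1}(i) and \eqref{pf}, the result is $\lesssim_Np(x',\eta t)=p(g_{h/\eta})$. This proves \eqref{dom} and Theorem \ref{t5}. \fin

\subsection{A logarithmic factor}

Identify $\R^6$ with $\C^3$, and set
\[
\Psi(z)=\big(|z|^2,\Re(z_1\bar z_2),\Im(z_1\bar z_2)\big),\qquad[a,b]=\Psi\Big(\frac{\imath a+b}2\Big)-\Psi\Big(\frac{\imath a-b}2\Big).
\]
If $\lambda\cdot\Psi(z)=\langle H(\lambda)z,z\rangle$ with $H(\lambda)$ Hermitian, then $U(\lambda)=\imath H(\lambda)$. So this bracket defines a step-two Carnot group with $q=6$, $m=3$ and $Q=12$. The normalization of $|\lambda|$ plays no role here.

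The vectors $z=(\imath a_1+b_1)/2$ and $(\imath a_1-b_1)/2$ are independent, each with density proportional to $e^{-|z|^2/2}$. By \eqref{levy},
\[
A(\beta)=\frac1{2\pi}\Psi(z)+Z,
\]
with $Z=(Z_1,Z_2,Z_3)$ independent of $z$. For $\lambda$ near $(\pi,0,0)$ we have $0<H(\lambda)<2\pi I$, and so $\EE e^{\lambda\cdot Z}<\infty$. Hence $\EE e^{\pi Z_1+\varepsilon|Z|}<\infty$ for some $\varepsilon>0$.

Let $t=(T,0,0)$ with $T$ large, and fix $K\ge2$ with $\PP(|Z|\le K/2)>0$. If $|A(\beta)-t|\le K$, then $|z|^2/2=\pi(T-Z_1)+O(1)$. By Corollary \ref{c1}(i),
\[
p(0,t)\sim e^{-\pi T}\,\EE\Big[e^{\pi Z_1}\,\Big|\Big\{z\in\C^3;\ \Big|\frac{\Psi(z)}{2\pi}+Z-t\Big|\le K\Big\}\Big|\Big].
\]
Let $W(\ell)$ be the measure of $\{z;\ |\Psi(z)/2\pi-t|\le\ell\}$. The measure inside the expectation is at most $W(K+|Z|)$, and it is at least $W(K/2)$ when $|Z|\le K/2$. In the variables $u_j=|z_j|^2/2\pi$,
\[
W(\ell)=c\,\big|\{u\in\R_+^3;\ (u_1+u_2+u_3-T)^2+u_1u_2\le\ell^2\}\big| .
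\]
Thus $W(\ell)\lesssim\ell^3\ln T$ for all $\ell\ge1$, and $W(1)\gtrsim\ln T$. We conclude that $p(0,t)\sim e^{-\pi T}\ln T$. For $g=(0,(1,0,0))$, \eqref{scal} then gives $d^2(g)=4\pi$ and
\[
p_h(g)\sim h^{-6}\,|\ln h|\,e^{-\frac{d^2(g)}{4h}},\qquad h\to0^+ .
\]
This proves Proposition \ref{plog}. \fin

\end{document}
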